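\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\der}{\partial}
\newcommand{\id}{\mathrm{id}}
\newtheorem{The}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Rem}{Remark}

\begin{document}

\title[The critical Sobolev exponent for contact rigidity]
{The critical Sobolev exponent for contact rigidity in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a.e.\ differentiable homeomorphisms of contact 3-manifolds that solve the contact equations almost everywhere and belong to $W^{1,p}$ together with their inverses. For $p\ge2$ they can be uniformly approximated by smooth contactomorphisms. In particular, no overtwisted manifold embeds in this way into the Heisenberg group $\H^1$. For $p<2$ such embeddings exist, and any two cooriented positive contact structures on a closed oriented 3-manifold become equivalent.
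\end{abstract}
\maketitle

We identify the Heisenberg group $\H^1$ with $\R^3$, endowed with the form and the dilations
\[
\alpha_0=dx_3+x_2\,dx_1-x_1\,dx_2,\qquad \delta_r(x)=(rx_1,rx_2,r^2x_3).
\]
The kernel of $\alpha_0$ is the horizontal distribution. By Darboux's theorem, it is the local model of all contact structures in dimension three. Throughout, $M$ and $N$ are connected smooth 3-manifolds without boundary, with cooriented contact structures $\xi=\ker\alpha$ and $\eta=\ker\beta$. Orientations and volumes are given by $\alpha\wedge d\alpha$ and $\beta\wedge d\beta$, and the Reeb fields are $R$ and $R'$. Both manifolds are properly embedded in Euclidean spaces, to which all norms and Sobolev classes refer. Diffeomorphisms and contactomorphisms are smooth, and $B_r$ is the Euclidean ball of radius $r$ about $0\in\R^3$.

\begin{Def}\label{def}
A homeomorphism $f:M\to N$ is a \emph{$W^{1,p}$ contact equivalence} if $f$ and $f^{-1}$ belong to $W^{1,p}_{loc}$, $f$ is a.e.\ differentiable, and for some function $\lambda$
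\begin{equation}\label{contact}
f^*\beta=\lambda\,\alpha\quad\text{a.e.\ in }M.
\end{equation}
\end{Def}

\begin{Rem}
Equation \eqref{contact} says that $Df$ maps $\xi$ into $\eta$. Nothing is assumed on the sign or the zeros of $\lambda$, or on the rank of $Df$. For $p>2$ the differentiability assumption is automatic, see \cite[Chapter 2]{HK}.
\end{Rem}

\begin{Def}
A contact manifold is \emph{overtwisted} if it contains an embedded disc whose tangent planes along the boundary are the contact planes. Otherwise it is \emph{tight}. A \emph{Legendrian graph} is a finite union of smooth embedded compact arcs tangent to $\xi$, which meet only at their endpoints and leave each vertex in distinct directions.
\end{Def}

\begin{Rem}
We use the neighbourhood and approximation theorems for Legendrian and transverse arcs \cite{Ge}, the basic theory of convex surfaces \cite{Gi91,Ho}, and the following results.
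\begin{itemize}
\item[(A)] A homeomorphism of smooth 3-manifolds can be approximated by diffeomorphisms in the fine $C^0$ topology. It can be left unchanged on a compact set near which it is already a diffeomorphism \cite{Mo,Mu}.
\item[(B)] A topological embedding $B_2\to\R^3$ uniformly close to the inclusion can be modified on a compact set to an embedding that equals the inclusion on $B_{3/2}$. The new embedding tends to the inclusion when the old one does \cite[Theorem 5.1]{EK}.
\item[(C)] In a compact Riemannian 3-ball with strictly convex boundary, a smooth simple closed curve on the boundary spans a disc of least area among all maps of the disc. This disc is smoothly embedded and meets the boundary transversally, only along the curve \cite{MY}.
\item[(D)] $\H^1$ is tight \cite{Be}, and every tight contact manifold diffeomorphic to $\R^3$ is contactomorphic to $\H^1$ \cite{El93}. Two tight structures on a closed 3-ball that agree near the boundary are isotopic relative to the boundary \cite{El92}.
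\end{itemize}
\end{Rem}

We first treat $p=2$, aiming at the approximation result of Theorem~\ref{rigid}. Its failure for $p<2$ is the content of Theorem~\ref{flex}. The constants in the next lemma are uniform on compact sets.

\begin{Lem}\label{factor}
Let $f$ be a $W^{1,2}$ contact equivalence and let $g=f^{-1}$. Up to replacing $\beta$ by $-\beta$, we have $\lambda>0$ a.e. The function $G=\lambda\,(|Dg|\circ f)$ belongs to $L^2_{loc}$, and for every smooth section $X$ of $\xi$ we have a.e.
\begin{equation}\label{horiz}
f^*d\beta=\lambda\,d\alpha\ \text{ on }\xi,\qquad |Df\,X|\le CG|X|,\qquad |X\lambda|\le CG\lambda|X|,
\end{equation}
where $X\lambda\in L^1_{loc}$ is the distributional derivative. For every Borel function $E\ge0$,
\begin{equation}\label{area}
\int_M\lambda^2\,E\circ f\le\int_NE.
\end{equation}
\end{Lem}

\begin{proof}
Since $f$ is continuous and of class $W^{1,2}_{loc}$, mollification gives $d(\lambda\alpha)=f^*d\beta$ in the sense of distributions. Evaluating this on $\xi$ gives the first formula in \eqref{horiz}. Evaluating it on $(X,R)$ gives
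\[
X\lambda=d\beta(Df\,X,Df\,R)\in L^1_{loc}.
\]
The Jacobian of $f$ is therefore $\lambda^2$, and \eqref{area} follows from the area formula. In particular, $Dg\circ f=(Df)^{-1}$ a.e.\ on $\{\lambda\ne0\}$. Put $G=|\lambda|\,(|Dg|\circ f)$ on this set and $G=0$ elsewhere. Then $G\in L^2_{loc}$ by \eqref{area}.

Where $\lambda\neq0$, the map $Df:\xi\to\eta$ has determinant $\lambda$, so its norm is at most $CG$. Moreover, $Df\,R=\lambda R'+Df\,V$ with $V\in\xi$. The vector $V$ is the projection of $-\lambda(Df)^{-1}R'$ to $\xi$ along $R$, so $|V|\le CG$, and
\[
X\lambda=d\beta(Df\,X,Df\,V)=\lambda\,d\alpha(X,V).
\]
If $X$ does not vanish, then $\lambda$ is absolutely continuous on a.e.\ integral curve of $X$. Hence $X\lambda=0$ a.e.\ on $\{\lambda=0\}$, and $|X\lambda|\le CG|\lambda||X|$ a.e. By Gronwall's inequality, $\operatorname{sgn}\lambda\in\{-1,0,1\}$ is constant on a.e.\ integral curve. So the distribution $\operatorname{sgn}\lambda$ is annihilated by sections of $\xi$ and by their brackets, and it is constant.

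It remains to exclude $\lambda=0$ a.e. In that case $f^*\beta=0$ and $f^*d\beta=0$, so $Df$ has rank at most one, as in \cite{Ma}. Take a coordinate ball $B\subset M$ with $f(\overline B)$ inside a chart diffeomorphic to $\R^3$. On this chart choose a 2-form $\sigma$ such that $d\sigma$ has integral one and compact support in $f(B)$. Let $\varphi\in C_c^\infty(B)$ equal one near $g(\operatorname{supp}d\sigma)$. For mollifications $f_k$ close to $f$, the degree formula gives
\[
\int d\varphi\wedge f_k^*\sigma=-\int\varphi\,f_k^*d\sigma=\pm1.
\]
This is impossible, since $f_k^*\sigma\to f^*\sigma=0$ in $L^1$.
\end{proof}

Mollifying an embedded Sobolev surface may create self-intersections. The next lemma removes them while controlling a given 2-form. The one after it uses this control to find a Legendrian arc on the new surface.

\begin{Lem}\label{dehn}
Let $Q\subset\R^3$ be a bounded open box with coordinates $(s,y,t)$, and let $\iota$ be the inclusion of the nonempty rectangle $\Delta=Q\cap\{y=0\}$. Let $w:\Delta\to Q$ be a continuous $W^{1,2}$ map, equal to $\iota$ outside a compact set. For every smooth 2-form $\omega$ on $\overline Q$ and every $\ep>0$ there is a compactly supported diffeomorphism $\kappa$ of $Q$ with
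\[
\int_\Delta|(\kappa\circ\iota)^*\omega|\le\int_\Delta|w^*\omega|+\ep.
\]
\end{Lem}

\begin{proof}
Mollifying $w-\iota$, we may assume that $w$ is smooth. Take a smooth compact convex body $W\subset Q$ whose interior contains the support of $w-\iota$ and its image under $w$. In dimension three, every scalar product on 2-vectors is induced by a unique scalar product on vectors. So for $a>0$ there is a Riemannian metric on $W$ in which a 2-vector $z$ has norm
\[
\big(\omega(z)^2+a^2|z|^2\big)^{1/2}.
\]
Multiply this metric by a function uniformly close to one, with large outward derivative along $\der W$. Then $\der W$ becomes strictly convex. By (C), the curve $\Delta\cap\der W$ spans an embedded disc $D$ whose area is at most that of $w|_{\Delta\cap W}$. If $a$ is small and the factor is close enough to one, we get
\[
\int_D|\omega|\le\int_{\Delta\cap W}|w^*\omega|+\ep/2.
\]
The surfaces $D$ and $\Delta\setminus W$ meet $\der W$ transversally from opposite sides. We round the corner of their union, adding arbitrarily little area. The result is a smooth properly embedded disc in $Q$ that agrees with $\Delta$ near $\der Q$. By Alexander's theorem, it is the image of $\Delta$ under a compactly supported diffeomorphism.
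\end{proof}

\begin{Lem}\label{leaf}
Let $b$ be a smooth 1-form on a closed rectangle in the $(s,t)$-plane. Suppose that $b$ vanishes near the top and bottom sides, and is a nonnegative multiple of $dt$ near the left and right sides. Let $I$ be the left side. If $\int|db|<\int_Ib$, then the left and right sides are joined by a smooth embedded arc along which $b$ is nonzero and which is tangent to $\ker b$.
\end{Lem}

\begin{proof}
Define $Y$ by $i_Y(ds\wedge dt)=b$, so that $db=\operatorname{div}Y\,ds\wedge dt$. Let $I_+\subset I$ be the set where $b\ne0$. An orbit starting on $I_+$ cannot return to $I$, and it can leave the rectangle only through the right side. Suppose that none does. Then the flow defines an injective map $\Psi$ from $[0,\infty)\times I_+$ into the rectangle. Its Jacobian $j(\sigma,t)$ is positive and satisfies $\der_\sigma j=j\,(\operatorname{div}Y)\circ\Psi$. By injectivity,
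\[
\int_{I_+}j(\sigma,t)\,dt\ge\int_Ib-\int|db|>0\quad\text{for all }\sigma\ge0.
\]
Thus the image of $\Psi$ has infinite area, which is absurd.
\end{proof}

Let $e:[0,1]\to M$ be an edge of a Legendrian graph. Its \emph{ribbon} $P(s,t)$ is obtained by following the Reeb flow from $e(s)$ for a time $t$ in a small fixed compact interval about $0$. It is an embedding, and $P^*\alpha=dt$. We extend $(s,t)$ to coordinates $(s,y,t)$ near the ribbon, in which the ribbon lies in $\{y=0\}$.

\begin{Lem}\label{generic}
Let $f$ be a $W^{1,2}$ contact equivalence with $\lambda>0$, and let $\Gamma\subset M$ be a Legendrian graph. After composing $f$ with a compactly supported contactomorphism of $M$, which changes $f$ uniformly as little as we wish, there are $\lambda_0>0$ and a sequence of values $r\to0$ with the following properties for every edge. Here $u=f\circ P$ and $g=f^{-1}$.
\begin{itemize}
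\item[(a)] $u\in W^{1,2}$, and a.e.\ $Du=(Df\circ P)DP$ and $u^*\beta=(\lambda\circ P)\,dt$.
\item[(b)] For dyadic $s$, the map $f$ is differentiable at $e(s)$. At this point \eqref{contact} and the first formula of \eqref{horiz} hold, with $\lambda\ge\lambda_0$.
\item[(c)] $Df\circ e\in L^2(0,1)$, and for every dyadic $s_0$ and every $K>0$
\begin{gather*}
\int_0^1\!\!\int_{-r}^r|Df(P(s,t))-Df(e(s))|^2\,dt\,ds=o(r),\\
\int_{|s-s_0|\le Kr}\int_{-r}^r|Df(P(s,t))-Df(e(s_0))|^2\,dt\,ds=o(r^2).
\end{gather*}
\item[(d)] There are smooth functions $\tau_k$ on $N$, converging uniformly to $t\circ g$ near the image of $u$, such that $\int|u^*(d\tau_k\wedge\beta)|\to0$.
\end{itemize}
\end{Lem}

\begin{proof}
We use an averaging argument in the style of Fuglede's lemma. Compose the flows of finitely many compactly supported contact vector fields that span $TM$ near the ribbons. This gives contactomorphisms $\psi_a$, with $a$ in a small closed Euclidean ball $A$ and $\psi_0=\id$, such that $a\mapsto\psi_a(x)$ is a submersion for all $x$ in the ribbons. Hence there is a compact set $F\subset M$ with
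\begin{equation}\label{average}
\int_A|E(\psi_a(x))|\,da\le C\int_F|E|
\end{equation}
for all these $x$ and all Borel functions $E$. We show that $f\circ\psi_a$ works for a.e.\ $a$.

By \eqref{average} and Fubini's theorem, an integrable function is, for a.e.\ $a$, integrable on $P_a=\psi_a\circ P$ and on $\psi_a\circ e$, and finite at the dyadic points of $\psi_a\circ e$. The same applies to null sets. It also applies to convergence in $L^1$, after passing to a subsequence with summable errors. Applied to smooth approximations of $f$, this gives (a). It also gives (b), except for the lower bound.

By \eqref{horiz}, the derivatives of $\log(\lambda+1/j)$ along $\xi$ are bounded by $CG$. By Friedrichs' lemma, this function is a limit of smooth functions in $L^1(F)$, together with these derivatives. We pass to this limit and then let $j\to\infty$. For a.e.\ $a$ and all dyadic $s$ we obtain
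\[
|\log\lambda(\psi_ae(s))-\log\lambda(\psi_ae(0))|\le C\int_0^1G(\psi_ae(s'))\,ds'<\infty.
\]
This completes (b).

By \eqref{average} and the density of continuous functions in $L^2$, the integral $\int_A|Df(\psi_ax)-Df(\psi_ax')|^2da$ tends to zero uniformly as $|x-x'|\to0$ on the ribbons. So the integrals in (c), divided by $r$ and $r^2$ respectively, tend to zero in $L^1(A)$. A diagonal argument over dyadic $s_0$ and integer $K$ gives (c).

Finally, let $g_k$ be smooth maps into the ambient space of $M$ that converge to the inverse $g$ of the original $f$, locally uniformly and in $W^{1,2}_{loc}$. By \eqref{area},
\[
E_k=\lambda^2\,\big(|Dg|\,|Dg_k-Dg|\big)\circ f\longrightarrow0\quad\text{in }L^1(F).
\]
Hence along a subsequence $\int E_k\circ P_a\to0$ for a.e.\ $a$. Fix such an $a$, and let $T$ be a smooth function on the ambient space that agrees with $t\circ\psi_a^{-1}$ near the image of $P_a$. Put $\tau_k=T\circ g_k$ and $u=f\circ P_a$. We have $Dg(u)\,\der_su=\der_sP_a$ and $dT(\der_sP_a)=0$. Also $|\der_su|\le CG\circ P_a$, by \eqref{horiz}. Therefore
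\[
|u^*(d\tau_k\wedge\beta)|\le C\,E_k\circ P_a+C\,(\lambda\circ P_a)\sup_{f(F)}|g_k-g|,
\]
and (d) follows.
\end{proof}

\begin{Lem}\label{graph}
Let $f$ and $\Gamma$ be as in Lemma~\ref{generic}. Then $f$ is a uniform limit of diffeomorphisms $M\to N$, each of which is a contactomorphism on some neighbourhood of $\Gamma$.
\end{Lem}

\begin{proof}
We may assume (a)--(d). Fix $\ep>0$. Below, $r\to0$ along the sequence of Lemma~\ref{generic}, and constants do not depend on $r$.

\smallskip
\emph{Step 1: subdivision and charts.} We have $|u^*d\beta|\le C_0|Df\circ P|^2$ for some $C_0$. Subdivide $\Gamma$ at dyadic points so that each new edge satisfies $\operatorname{diam}f(e)<\ep$ and $C_0\int_e|Df|^2ds\le\lambda_0/8$. Shifting the parameter, we write $e:[0,\ell]\to M$, with endpoints $v$ and $v'$. Everything said at $v$ is also meant at $v'$. By (c),
\begin{equation}\label{small}
\int_0^\ell\!\!\int_{-r}^r|u^*d\beta|\le\lambda_0r/4+o(r).
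\end{equation}

Take Darboux charts centred at $v$ and $f(v)$, in which $\alpha$ and $\beta$ equal $\alpha_0$. By (b),
\[
Df(v)=\begin{pmatrix}A&z\\0&\lambda(v)\end{pmatrix},\qquad\det A=\lambda(v).
\]
This is the differential of a local contactomorphism fixing $0$. Indeed, for $z=0$ the linear map is itself contact, and the remaining shear is produced by the contact flow of a Hamiltonian $x_3(c_1x_1+c_2x_2)$. Changing the chart at $f(v)$ by this contactomorphism, we obtain
\begin{equation}\label{chart}
f(x)=x+o(|x|),\qquad P(s,t)=e(s)+(0,0,t),\qquad\beta=\mu\,\alpha_0,
\end{equation}
where $\mu$ is smooth and $\mu(0)=\lambda(v)\ge\lambda_0$. Charts at different vertices are taken disjoint.

\smallskip
\emph{Step 2: straightening at the vertices.} Fix $K$ so large that, for every edge at $v$, the coordinate box $[0,2r]\times[-r,r]^2$ lies in $B_{Kr}$. Let $\zeta\in C_c^\infty(B_{2K})$ take values in $[0,1]$ and equal one on $B_K$. Put
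\[
\tilde f(x)=f(x)+\zeta(x/r)\big(x-f(x)\big)
\]
near each vertex, $\tilde f=f$ elsewhere, and $\tilde u=\tilde f\circ P$. We apply (B) to the rescaled maps $f(Krx)/(Kr)$, and then apply (A). This gives a diffeomorphism $h:M\to N$, depending on $r$, which in the charts is the identity on $B_{Kr}$. It satisfies $h=f+o(r)$ on $M$ and
\begin{equation}\label{close}
g\circ h=\id+o(r),\qquad h^{-1}\circ\tilde f=\id+o(r)\quad\text{near }\Gamma.
\end{equation}

For a small constant $c\in(0,1)$ define, in the coordinates of $e$,
\begin{gather*}
Q_e=(r,\ell-r)\times(-cr,cr)\times(-r,r),\\
Q_e^+=\{0<s<\ell,\ |y|<c\min(s,\ell-s,r),\ |t|<r\}\supset Q_e.
\end{gather*}
Let $\theta_v^\sigma$ be the flow of a fixed contact vector field, supported in the chart at $f(v)$ and equal to $\der_{x_3}$ near $0$. Put
\[
W_e=\bigcup_{|\sigma|,|\sigma'|\le r}\theta_v^\sigma\theta_{v'}^{\sigma'}h(Q_e^+).
\]
We claim that, if $c$ and then $r$ are small, these open sets are pairwise disjoint and contain no image of a vertex.

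As $r\to0$, the set $W_e$ shrinks to $f(e)$. It therefore suffices to check the claim in a small fixed ball about $f(v)$. There $\theta_v^\sigma$ preserves the projection $\pi(x)=(x_1,x_2)$. On $Q_e^+$ we have $\pi(x)=s\,\pi(\dot e(0))+O(cs+s^2)$. If $s\le r$, then $h(x)=x$. If $s\ge r$, then $|x|\le Cs$ and $h(x)=x+o(|x|)+o(r)$. In both cases $\pi(h(x))$ is nonzero and lies in a narrow sector about $\pi(\dot e(0))$. These sectors are disjoint for different edges at $v$, which proves the claim.

\smallskip
\emph{Step 3: an almost closed form.} Fix an edge, and let $\Delta=Q_e\cap\{y=0\}$. By (d), choose $k=k(r)$ with
\[
|\tau_k-t\circ g|\le r^2\ \text{ near }f(e),\qquad\int|u^*(d\tau_k\wedge\beta)|\le r^3.
\]
Let $t_v$ be the coordinate function $t$, transferred to a neighbourhood of $f(v)$ by the charts, and let $\zeta_r(x)=\zeta(x/(3r))$. Define $\tau=\zeta_rt_v+(1-\zeta_r)\tau_k$ near $f(v)$, similarly near $f(v')$, and $\tau=\tau_k$ elsewhere. By \eqref{chart}, $t_v-\tau_k=o(r)$ on $B_{6Kr}$. Hence \eqref{close} gives
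\begin{equation}\label{tau}
\tau\circ h=t+o(r)\quad\text{on }\overline Q_e.
\end{equation}
We claim that
\begin{equation}\label{dtau}
\int_\Delta|\tilde u^*(d\tau\wedge\beta)|=o(r^2).
\end{equation}

The modifications made at $v$ only affect $\Delta_v=\Delta\cap\{s\le K'r\}$, for some constant $K'$. By \eqref{chart} and (c),
\[
\sup_{\Delta_v}|\tilde u-P|=o(r),\qquad\int_{\Delta_v}|D\tilde u-DP|^2=o(r^2).
\]
In particular $\int_{\Delta_v}|D\tilde u|^2=O(r^2)$. Now write
\[
d\tau=\zeta_r\,dt_v+(t_v-\tau_k)\,d\zeta_r+(1-\zeta_r)\,d\tau_k.
\]
The first term contributes $o(r^2)$ to \eqref{dtau}, because $P^*(dt_v\wedge\beta)=0$. The second is uniformly $o(1)$, so it also contributes $o(r^2)$. Wherever $\zeta_r\circ\tilde u\ne1$ we have $\tilde u=u$. So the third term and the rest of $\Delta$ together contribute at most $r^3$. This proves \eqref{dtau}.

Fix $\rho\in C_c^\infty(-1/2,1/2)$ with $0\le\rho\le1$ and $\int\rho=1/2$, and put $\chi=\rho(\tau/r)$. From \eqref{small}, \eqref{dtau} and the bound on $\Delta_v$ we get
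\begin{equation}\label{almost}
\int_\Delta|\tilde u^*d(\chi\beta)|\le\lambda_0r/4+o(r).
\end{equation}

\smallskip
\emph{Step 4: a Legendrian arc.} In the coordinates of $e$, the map $w_0=h^{-1}\circ\tilde u$ differs from the inclusion $\iota$ by $o(r)$, and it equals $\iota$ for $s\le2r$ and for $s\ge\ell-2r$. Multiply $w_0-\iota$ by a cutoff function of $t$ that is one for $|t|\le2r/3$ and zero for $|t|\ge3r/4$, and add $\iota$. We obtain a map $w:\Delta\to Q_e$ as in Lemma~\ref{dehn}.

Let $\omega=h^*d(\chi\beta)$. By \eqref{tau}, $w^*\omega$ vanishes for $|t|\ge2r/3$, and elsewhere it equals $\tilde u^*d(\chi\beta)$. Lemma~\ref{dehn}, applied with error $r^2$, provides a diffeomorphism $\kappa_e$ of $Q_e$. The boxes are disjoint by Step 2, so we may define $h_1=h\circ\kappa_e$ on each $Q_e$ and $h_1=h$ elsewhere. By \eqref{almost}, the smooth form $b=(h_1\circ P)^*(\chi\beta)$ satisfies
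\[
\int_\Delta|db|\le\lambda_0r/4+o(r).
\]
It vanishes near $t=\pm r$, and it equals $\rho(t/r)(\mu\circ P)\,dt$ near the left and right sides. Its integral over the left side is at least $\lambda_0r/2+o(r)$. For small $r$, Lemma~\ref{leaf} gives an arc from $(r,t_0)$ to $(\ell-r,t_1)$. We extend it by horizontal segments to a smooth arc $\gamma$ from $(0,t_0)$ to $(\ell,t_1)$. The image of $\gamma$ under $h_1\circ P$ is Legendrian, and the surface $h_1\circ P$ is transverse to $\eta$ along it.

\smallskip
\emph{Step 5: joining the arcs.} Arcs across a rectangle are isotopic. So there is a smooth family $\gamma_\nu$, $0\le\nu\le1$, of properly embedded arcs in $[0,\ell]\times(-r,r)$ with $\gamma_0(s)=(s,0)$ and $\gamma_1=\gamma$. We can arrange that $\gamma_\nu(s)=(s,\nu t_0)$ near $s=0$ and $\gamma_\nu(s)=(s,\nu t_1)$ near $s=\ell$. Put
\[
\Sigma_\nu=\theta_v^{-\nu t_0}\circ\theta_{v'}^{-\nu t_1}\circ h_1\circ P,\qquad c_\nu=\Sigma_\nu\circ\gamma_\nu.
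\]
The embedded arcs $c_\nu$ have their interiors in $W_e$ and are framed by the surfaces $\Sigma_\nu$. By \eqref{chart}, neither the arcs nor their framings depend on $\nu$ near the endpoints. Extend this isotopy to an ambient one with compact support in $W_e$. Doing so for every edge and composing with $h_1$ gives a diffeomorphism $h_2$.

The map $h_2$ is contact near the vertices, and it sends $e$ onto the Legendrian arc $c_1$. The ribbon $P$ is transverse to $\xi$ along $e$, and $\Sigma_1$ is transverse to $\eta$ along $c_1$. Hence $h_2$ respects the contact framings, up to homotopy relative to the ends. By the neighbourhood theorem for Legendrian arcs, a further isotopy with compact support in $W_e$ makes $h_2$ contact near $e$.

All the changes made to $h$ preserve the disjoint sets $W_e$, whose diameters are at most $\ep+o(1)$. Thus $|h_2-f|\le\ep+o(1)$.
\end{proof}

\begin{The}\label{rigid}
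Let $f:M\to N$ be a $W^{1,p}$ contact equivalence with $p\ge2$. For every compact set $F\subset M$ and every $\ep>0$ there is a diffeomorphism $h:M\to N$ such that $|h-f|<\ep$ on $M$ and $h$ is a contactomorphism on a neighbourhood of $F$.
\end{The}

\begin{proof}
By Lemma~\ref{factor} we may assume $\lambda>0$. We use Giroux's contact cell decompositions \cite{Gi02}, see also \cite[Section 4]{Et}. A compact neighbourhood of $F$ has an arbitrarily fine cell decomposition whose 1-skeleton $\Gamma$ is a Legendrian graph, and such that $\xi$ has twisting $-1$ along the boundary of each 2-cell, relative to that cell. Call a \emph{star} the union of the cells that meet a given 3-cell. We take the decomposition so fine that each star, and its image under $f$, has diameter less than $\ep/4$ and lies in a Darboux chart.

Let $h_0$ be given by Lemma~\ref{graph} and sufficiently close to $f$. Then $\xi'=h_0^*\eta$ agrees with $\xi$ near $\Gamma$, and both structures are tight near each star. Choose a standard neighbourhood $H$ of $\Gamma$ near which they agree. The parts of the 2-cells outside $H$ are disjoint discs. They can be taken with Legendrian boundary of twisting $-1$ for $\xi$, hence also for $\xi'$.

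After a small perturbation, each disc is convex for both structures. By tightness, each of its two dividing sets is a single arc. Giroux's flexibility theorem \cite{Gi91}, \cite[Section 3]{Ho} then gives an isotopy, supported near the disc and relative to $H$, after which $\xi'=\xi$ near the disc. What remains of each 3-cell is a ball on which the two structures are tight and agree near the boundary. By (D), they can be matched on these balls.

We have found a diffeomorphism $\kappa$ with $\kappa^*\xi'=\xi$ near $F$. It is the composition of two maps, each supported in a disjoint union of sets whose images under $f$ have diameter less than $\ep/3$. Hence $h=h_0\circ\kappa$ has the required properties.
\end{proof}

\begin{Cor}\label{tight}
Let $f:M\to N$ be a $W^{1,p}$ contact equivalence with $p\ge2$. Then $M$ is tight if and only if $N$ is tight. In particular, $M$ cannot be overtwisted if $N$ is an open subset of $\H^1$. If $M$ is closed, then $M$ and $N$ are contactomorphic and $f$ is a uniform limit of contactomorphisms.
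\end{Cor}

\begin{proof}
Apply Theorem~\ref{rigid}, taking for $F$ an overtwisted disc of $M$, a compact neighbourhood of the preimage of an overtwisted disc of $N$, or $M$ itself.
\end{proof}

This corollary extends to global invariants a principle that was known for the Frobenius condition. Motivated by a question of Z.~M.~Balogh, R.~Hoefer-Isenegger and J.~T.~Tyson \cite{BHIT}, V.~Magnani \cite{Ma} proved that $\H^1$ contains no horizontal $W^{1,1}$ graphs and no horizontal $W^{1,4/3}$ parametrized surfaces. The exponent was lowered to one, in all Heisenberg groups, by Magnani, J.~Mal\'y and S.~Mongodi \cite{MMM} and by Balogh, P.~Haj{\l}asz and K.~Wildrick \cite{BHW}. The obstruction in these works is local, so it cannot distinguish between contact structures of the same dimension.

The closest work on the global side appears to be that of M.~Prasolov \cite{Pr}. He shows that Legendrian chord-arc links have the same classification as smooth ones, and he studies bi-Lipschitz contactomorphisms. In $C^0$ contact topology, see \cite{MS,DRS,SS}, approximability by contactomorphisms is taken as the definition of a contact homeomorphism. Theorem~\ref{rigid} derives it from equation \eqref{contact}.

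\medskip
We now show that the exponent $2$ cannot be lowered. For an orientation preserving diffeomorphism $\phi$ with Jacobian $J_\phi$, put
\[
\cN_p(\phi)=|D\phi|^p+|(D\phi)^{-1}|^pJ_\phi .
\]
The chain rule gives $\cN_p(\phi\circ\phi')\le(\cN_p(\phi)\circ\phi')\,\cN_p(\phi')$. For $r\le1$ we have $\cN_p(\delta_r)=r^p+r^{4-2p}$, which tends to zero with $r$ exactly when $p<2$. The next lemma localizes this fact.

\begin{Lem}\label{collapse}
For every compact set $A\subset\H^1$ there are contactomorphisms $\phi_j$ of $\H^1$, supported in a fixed compact set, such that for each $1\le p<2$ the functions $\cN_p(\phi_j)$ are uniformly bounded and tend to zero uniformly on $A$.
\end{Lem}

\begin{proof}
Conjugating by a dilation, we may assume $A\subset B_1$. On $\H^1\setminus\{0\}$ use the coordinates $(q,\tau)\mapsto\delta_{e^\tau}q$, with $q\in S^2$. They give the usual normal form near a convex surface,
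\[
\alpha_0=e^{2\tau}(\gamma+m\,d\tau),\qquad\gamma=\alpha_0|_{S^2},\quad m=2q_3.
\]
The contact condition says that $\Omega=m\,d\gamma+\gamma\wedge dm$ is an area form on $S^2$. Define $Y$ by $i_Y\Omega=\gamma$, and let $Z=mY$. Then $\gamma(Y)=0$ and $m\,i_Yd\gamma=(1+Ym)\gamma$, so
\[
L_Z\gamma=(1+Ym)\gamma,\qquad Zm=(Ym)\,m.
\]
Thus the flow $\vartheta_\sigma$ of $Z$ satisfies $\vartheta_\sigma^*\gamma=e^\sigma k_\sigma\gamma$ and $m\circ\vartheta_\sigma=k_\sigma m$, with the same positive function $k_\sigma$. Consequently, for every increasing diffeomorphism $T$ of $\R$, the map
\begin{equation}\label{radial}
(q,\tau)\longmapsto\big(\vartheta_{\log T'(\tau)}(q),\,T(\tau)\big)
\end{equation}
multiplies $\gamma+m\,d\tau$ by $T'k_{\log T'}$, and so it is a contactomorphism.

Let $\zeta:\R\to[0,1]$ be smooth, zero on $(-\infty,1]$ and one on $[2,\infty)$. We take
\[
T_j(\tau)=\tau-\int_\tau^\infty\zeta(j\sigma)\,(1-\zeta(\sigma))\,\sigma^{-2}\,d\sigma .
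\]
The resulting map $\phi_j$ is the identity for $\tau\ge2$. On $B_1$ it is the dilation by $e^{T_j(0)}$, and $T_j(0)\to-\infty$. For $1/j\le\tau\le1/2$ we have $T_j(\tau)\le3/2-1/(2\tau)$, while $T_j'=1$ for $\tau\le1/j$. Also $1\le T_j'\le1+\tau^{-2}$ and $|T_j''|\le C\tau^{-3}$ for $\tau>0$. Hence
\[
T_j'+|T_j''|\le C(1+|T_j|)^3\quad\text{on }[0,2].
\]
Since $|D\vartheta_\sigma|\le e^{C|\sigma|}$, the differential of \eqref{radial} and its inverse are bounded there by a fixed power of $2+|T_j|$. Returning to Euclidean coordinates, for $0\le\tau\le2$ we get
\[
\cN_p(\phi_j)\le C(1+|T_j|)^C\big(e^{pT_j}+e^{(4-2p)T_j}\big).
\]
This is bounded uniformly in $j$, because $T_j\le2$ and $p<2$.
\end{proof}

We call \emph{defect} of two contact structures on $M$ the closure of the set where they differ as cooriented plane fields. From now on, volumes and distances in $M$ are those of a fixed Riemannian metric.

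\begin{Lem}\label{split}
Let $\xi,\eta$ be contact structures on $M$ that induce the same orientation, with defect contained in a relatively compact open set $O$. For every $\ep>0$ there are a diffeomorphism $h$, compactly supported in $O$ and $\ep$-close to the identity, and open sets $U,V\subset O$ such that:
\begin{itemize}
\item[(i)] the defect of $\xi$ and $h^*\eta$ lies in $U\cup V$;
\item[(ii)] each of $(U,\xi)$ and $(V,h^*\eta)$ is a finite disjoint union of open sets of diameter less than $\ep$ that are contactomorphic to $\H^1$;
\item[(iii)] $U\cup V$ and $h(U\cup V)$ have volume less than $\ep$.
\end{itemize}
\end{Lem}

\begin{proof}
On a small open ball $B$ both structures are tight. By (D) there is a contactomorphism $c:(B,\xi)\to(B,\eta)$. It preserves orientation, and the symmetry $(x_1,-x_2,-x_3)$ of $\H^1$ allows us to make it preserve coorientations. By the disc theorem, the restriction of $c$ to any smooth closed ball $A\subset B$ extends to a compactly supported diffeomorphism of $B$. Pulling back $\eta$ by it removes the defect from the interior of $A$.

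We do this in finitely many disjoint small balls that nearly fill $O$ in volume, choosing $A$ so that both $A$ and $c(A)$ nearly fill $B$. We obtain a diffeomorphism $h_1$, close to the identity, and an open set $O'\subset O$ containing the defect of $\xi$ and $h_1^*\eta$, such that $O'$ and $h_1(O')$ have volume less than $\ep$.

Now take a very fine smooth triangulation. The same operation, in tiny balls, removes the defect from the vertices. On each edge that still meets the defect, choose a compact subarc $e'$ of the open edge whose interior contains this intersection. Moving the triangulation slightly, we make $e'$ positively transverse to $\xi$. Near its ends, $e'$ is then positively transverse to both structures. A $C^0$-small isotopy, supported near a compact part of its interior, carries it to an arc positively transverse to the second structure. By the neighbourhood theorem for transverse arcs, this map can be made contact near $e'$.

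These moves define a diffeomorphism $h_2$ such that, for $h=h_1\circ h_2$, the defect of $\xi$ and $h^*\eta$ misses the 1-skeleton. Let $U$ be the union of the open 3-simplices that meet this defect. For every 2-face that meets it, take the open double pyramid spanned by the face and the barycentres of the two adjacent 3-simplices. Let $V$ be the union of these disjoint double pyramids. Then (i) holds.

If the triangulation is fine enough, then $h$ is $\ep$-close to the identity, and $U$, $V$ and the support of $h_2$ lie in $O'$. This gives (iii). Moreover, the components of $U$ lie in Darboux charts of $\xi$, and $h_2$ maps the components of $V$ into Darboux charts of $h_1^*\eta$. So (ii) follows from (D).
\end{proof}

\begin{The}\label{flex}
Let $M$ and $N$ be closed. Every orientation preserving homeomorphism $M\to N$ is a uniform limit of homeomorphisms $f$ that are $W^{1,p}$ contact equivalences for all $1\le p<2$ and restrict to smooth contactomorphisms between open sets of full measure.

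For $M$, $\xi$, $\eta$ and $O$ as in Lemma~\ref{split}, there are such homeomorphisms $(M,\xi)\to(M,\eta)$ that are arbitrarily close to the identity and equal to it outside $O$.
\end{The}

\begin{proof}
By (A), the first statement follows from the second with $O=M$. To prove the second, we repeatedly shrink the sets $U$ in the source and the sets $V$ in the target.

Fix $\ep>0$, and put $\eta_0=\eta$, $O_0=O$ and $\ep_1=\ep$. At stage $k\ge1$, apply Lemma~\ref{split} to $\xi$, $\eta_{k-1}$, $O_{k-1}$ and $\ep_k$. We get $h_k$, $U_k$, $V_k$, and we put $\eta_k=h_k^*\eta_{k-1}$. Choose compact sets $A_k\subset U_k$ and $A_k'\subset V_k$, and an open set $O_k$ containing the defect of $\xi$ and $\eta_k$, with
\[
\overline O_k\subset\operatorname{int}A_k\cup\operatorname{int}A_k'.
\]
Lemma~\ref{collapse}, used in each component, gives contactomorphisms $\phi_{k,j}$ of $\xi$, supported in $U_k$ and associated with $A_k$. It also gives contactomorphisms $\psi_{k,j}$ of $\eta_k$, supported in $V_k$ and associated with $A_k'$. For indices $j_1,j_2,\dots$, \emph{to be chosen only at the end}, write $\phi_k=\phi_{k,j_k}$, $\psi_k=\psi_{k,j_k}$ and
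\[
\Phi_k=\phi_1\circ\dots\circ\phi_k,\qquad
\Psi_k=(h_1\circ\psi_1)\circ\dots\circ(h_k\circ\psi_k).
\]
Then $\Phi_k^*\xi=\xi$ and $\Psi_k^*\eta=\eta_k$. The Lipschitz constants and Jacobians of $\Phi_k$ and $\Psi_k$ are bounded by some $L_k\ge1$, independently of the indices. We complete the stage by choosing $\ep_{k+1}\le2^{-k}\ep/L_k$ so small that every closed ball of radius $2\ep_{k+1}$ centred in $O_k$ lies in $A_k$ or in $A_k'$.

Whatever the indices, $\Phi_k$, $\Psi_k$ and their inverses converge uniformly. Hence $f_k=\Psi_k\circ\Phi_k^{-1}$ converges uniformly to a homeomorphism $f$, and $f_k^{-1}\to f^{-1}$. The map $f$ is $C\ep$-close to the identity, with $C$ absolute, and it is the identity outside $O$. Outside $\Phi_k(\overline O_k)$ we have $f=f_k$, which is smooth and contact there. Moreover,
\[
\Phi_k(\overline O_k)\subset\Phi_{k-1}(U_k\cup V_k),\qquad
\Psi_k(\overline O_k)\subset\Psi_{k-1}h_k(U_k\cup V_k),
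\]
and both sets have volume at most $L_{k-1}\ep_k\to0$. So $f$ is a smooth contactomorphism between open sets of full measure.

We now choose the indices. Let $p_k=2-1/k$. For $x\in O_k$, the choice of $\ep_{k+1}$ ensures that
\[
\phi_{k+1}(x)\in A_k\quad\text{or}\quad h_{k+1}\psi_{k+1}(x)\in A_k'.
\]
Estimate $\cN_{p_k}(\Phi_{k+1})\,\cN_{p_k}(\Psi_{k+1})$ at $x$ by the chain rule. All factors are bounded independently of the indices. One of them is $\cN_{p_k}(\phi_k)$ at a point of $A_k$, or $\cN_{p_k}(\psi_k)$ at a point of $A_k'$. We can therefore fix $j_k$ so large that the product is at most $2^{-k}$ on $O_k$, whatever the other indices are.

Since $\Phi_{k+1}(O_k)=\Phi_k(O_k)$ and $\Psi_{k+1}(O_k)=\Psi_k(O_k)$, a change of variables gives
\[
\int_{\Phi_k(O_k)}|Df_{k+1}|^{p_k}+\int_{\Psi_k(O_k)}|D(f_{k+1}^{-1})|^{p_k}\le2^{-k}\operatorname{vol}(O).
\]
Now $f_{k+1}=f_k$ outside $\Phi_k(O_k)$, and this set lies in $\Phi_{k-1}(O_{k-1})$. For fixed $p<2$ and large $k$, H\"older's inequality thus yields
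\[
\|Df_{k+1}-Df_k\|_{L^p}\le C\,2^{-k/2}.
\]
The same holds for the inverses. Hence $f$ and $f^{-1}$ belong to $W^{1,p}_{loc}$.
\end{proof}

\begin{Cor}
There is an overtwisted contact structure on $\R^3$ that admits a $W^{1,p}$ contact equivalence onto $\H^1$ if and only if $1\le p<2$.
\end{Cor}

\begin{proof}
A full Lutz twist along a transverse knot of $\H^1$ gives an overtwisted structure that is standard outside a compact set \cite{Ge}. Apply Theorem~\ref{flex} and Corollary~\ref{tight}.
\end{proof}

\begin{Rem}
Producing Sobolev homeomorphisms by modifications on smaller and smaller sets is a familiar technique, see for instance S.~Hencl's homeomorphism with zero Jacobian \cite{He}. The maps of Theorem~\ref{flex} have positive Jacobian a.e. They and their inverses also preserve null sets, so adding these conditions to Definition~\ref{def} would not change the critical exponent.
\end{Rem}

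Two questions remain open here. We do not know whether a.e.\ differentiability can be dropped from Theorem~\ref{rigid} at the single exponent $p=2$. We also have no analogue of that theorem for manifolds modelled on $\H^n$ with $n\ge2$, where neither Lemma~\ref{dehn} nor (D) is available.

\begin{thebibliography}{99}

\bibitem{BHW} Z.~M.~Balogh, P.~Haj{\l}asz, K.~Wildrick, \emph{Weak contact equations for mappings into Heisenberg groups}, Indiana Univ. Math. J. 63 (2014), 1839--1873.

\bibitem{BHIT} Z.~M.~Balogh, R.~Hoefer-Isenegger, J.~T.~Tyson, \emph{Lifts of Lipschitz maps and horizontal fractals in the Heisenberg group}, Ergodic Theory Dynam. Systems 26 (2006), 621--651.

\bibitem{Be} D.~Bennequin, \emph{Entrelacements et \'equations de Pfaff}, Ast\'erisque 107--108 (1983), 87--161.

\bibitem{DRS} G.~Dimitroglou Rizell, M.~G.~Sullivan, \emph{$C^0$-limits of Legendrian knots and contact non-squeezing}, arXiv:2201.04579.

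\bibitem{EK} R.~D.~Edwards, R.~C.~Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971), 63--88.

\bibitem{El92} Y.~Eliashberg, \emph{Contact 3-manifolds twenty years since J.~Martinet's work}, Ann. Inst. Fourier 42 (1992), 165--192.

\bibitem{El93} Y.~Eliashberg, \emph{Classification of contact structures on $\R^3$}, Internat. Math. Res. Notices (1993), no.~3, 87--91.

\bibitem{Et} J.~B.~Etnyre, \emph{Lectures on open book decompositions and contact structures}, arXiv:math/0409402.

\bibitem{Ge} H.~Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem{Gi91} E.~Giroux, \emph{Convexit\'e en topologie de contact}, Comment. Math. Helv. 66 (1991), 637--677.

\bibitem{Gi02} E.~Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM Beijing 2002, Vol.~II, 405--414.

\bibitem{He} S.~Hencl, \emph{Sobolev homeomorphism with zero Jacobian almost everywhere}, J. Math. Pures Appl. 95 (2011), 444--458.

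\bibitem{HK} S.~Hencl, P.~Koskela, \emph{Lectures on mappings of finite distortion}, Lecture Notes in Math. 2096, Springer, 2014.

\bibitem{Ho} K.~Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. 4 (2000), 309--368.

\bibitem{Ma} V.~Magnani, \emph{Nonexistence of horizontal Sobolev surfaces in the Heisenberg group}, arXiv:0903.2214.

\bibitem{MMM} V.~Magnani, J.~Mal\'y, S.~Mongodi, \emph{A low rank property and nonexistence of higher dimensional horizontal Sobolev sets}, arXiv:1212.1563.

\bibitem{MY} W.~H.~Meeks III, S.-T.~Yau, \emph{The classical Plateau problem and the topology of three-dimensional manifolds}, Topology 21 (1982), 409--442.

\bibitem{Mo} E.~E.~Moise, \emph{Geometric topology in dimensions 2 and 3}, Springer, 1977.

\bibitem{MS} S.~M\"uller, P.~Spaeth, \emph{Gromov's alternative, Eliashberg's shape invariant, and $C^0$-rigidity of contact diffeomorphisms}, Internat. J. Math. 25 (2014).

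\bibitem{Mu} J.~Munkres, \emph{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. 72 (1960), 521--554.

\bibitem{Pr} M.~Prasolov, \emph{Legendrian Lavrentiev links}, arXiv:2404.13473.

\bibitem{SS} B.~Serraille, M.~Stoki\'c, \emph{$C^0$-contact geometry of surfaces in 3-manifolds}, arXiv:2509.02430.

\end{thebibliography}

\end{document}
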